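# Division rings and the power of non-commutative network coding

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct scalar linear index codes over a division ring that are polynomially shorter than all vector-linear codes, over all fields and with all block lengths. The construction rests on a duality theorem: if a pattern of matrix positions supports no complex block matrix of unexpectedly small rank, then any values placed on it can be completed to a low-rank matrix over a division ring. Combined with operator scaling, this gives codes of length $O(\sqrt n)$ for almost all $n$-vertex graphs, where scalar codes over fields need length $\Omega(n/\log n)$. It also gives explicit problems with $N$ messages, codes of length $O(N^{3/8})$ over a division ring, and vector-linear rate at least $N^{1/2}$ over every field. Hence a linear program containing every inequality derivable from common informations and the copy lemma still misses the vector-linear rate by a polynomial factor. The same example has two consequences in algebra. There is a division ring that is not linear sofic, and a tensor product of two division algebras can contain elements with $ab=1\neq ba$.

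## 1 Introduction

Network coding [1] studies the rate at which information can cross a network whose nodes may compute on what they receive. Much of what is known about this rate comes from two sources. Good codes are usually linear. Impossibility results usually come from linear programs whose constraints are inequalities on entropies or on dimensions of subspaces.

Blasiak, Kleinberg and Lubetzky [8] combined such programs with lexicographic products. They showed that vector-linear codes can be polynomially worse than non-linear ones, amplifying a constant gap of Dougherty, Freiling and Zeger [13]. They also pointed out that the worst-case quality of the available bounds was unknown. This leaves a basic question even within the linear theory: can dimension inequalities of the usual kind determine, or at least approximate, the vector-linear rate?

The standard way to prove such an inequality is to adjoin auxiliary variables and then apply submodularity. The auxiliary variables are common informations [14, 23] or conditionally independent copies [15, 28]. These arguments never use the commutativity of scalars, so their conclusions also hold for vector spaces over division rings. The same is true of the inequality that Bérczi et al. [7] obtained from tensor products of matroids.

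This would be no limitation if every division ring could be approximated by matrices, with error measured by normalized rank. Rings that admit such approximations are called *linear sofic* [4]. Whether all division rings are linear sofic is a rank-metric counterpart of the Connes embedding problem. Greenfeld [21] found a stably finite algebra that is not linear sofic, but it is not a division ring. Kühne, Pendavingh and Yashfe [24] found a matroid that is representable over a division ring and has no exact multilinear representation. An exact obstruction does not separate rates, since rates are limits. Linear codes over finite rings and modules achieve no rate beyond those achievable over fields [12].

We study these questions for *index coding* [5]. A server holds one message for each vertex of a directed graph $G$. Receiver $i$ wants message $i$ and already knows the messages of its out-neighbors. We write $\beta(G)$ for the optimal broadcast rate, $\lambda^{\mathbb F}(G)$ for the optimal vector-linear rate over a field $\mathbb F$, and $\operatorname{minrk}_R(G)$ for the length of a shortest scalar linear code over a ring $R$.

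The random graph $G_{n,1/2}$ is the standard test case. Its minrank over any field is $\Theta(n/\log n)$ [3, 20]. The proofs count codes, and they fail when the block length is unbounded. The best lower bounds we know of have order $\sqrt n$ for $\lambda^{\mathbb F}$ and order $\log n$ for $\beta$.

### 1.1 Contributions

Our main tool, the Completion Theorem of Section 3, turns the non-existence of certain complex matrices into the existence of a code over a division ring. Its hypothesis can be verified analytically, so the resulting codes need no algebraic structure in the graph. Below, $\|E\|$ is the operator norm.

**Theorem 1.1.** *There is a division algebra $D$ over $\mathbb C$ such that the following hold for every directed graph $G$.*

*(a) Let $E$ be a complex matrix with $E_{ij}=1$ whenever receiver $i$ does not know message $j$, including when $i=j$. Then $\operatorname{minrk}_D(G)\le 2\lceil\|E\|\rceil$.*

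*(b) If any two receivers have at most $s$ unknown messages in common, then $\operatorname{minrk}_D(G)\le 2s+2$.*

Let $b^*(G)$ be the linear programming bound that uses every inequality valid for subspaces over division rings of characteristic zero (see Section 5). It dominates the Shannon bound $b(G)$ of [8], and every strengthening of it by common informations or the copy lemma.

**Theorem 1.2.** *Every directed graph satisfies $b^*(G)\le\operatorname{minrk}_D(G)$. With probability tending to $1$,*
$$b^*(G_{n,1/2})\le \operatorname{minrk}_D(G_{n,1/2})\le(4+o(1))\sqrt n .$$

Thus the $\Theta(n/\log n)$ law for random graphs fails once scalars need not commute. Moreover, these inequalities cannot prove a lower bound of order larger than $\sqrt n$ on the vector-linear or the non-linear rate of a random graph.

Matrices do not commute either, so one might expect long vector-linear codes to match the codes of Theorem 1.1. They do not.

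**Theorem 1.3.** *(a) There is an explicit infinite family of directed graphs $G$ on $N$ vertices such that*
$$\operatorname{minrk}_D(G)\le(8+o(1))N^{3/8}\qquad\text{and}\qquad \lambda^{\mathbb F}(G)\ge N^{1/2}\ \text{ for every field }\mathbb F .$$

*(b) There is an explicit infinite family on $n$ vertices with $\operatorname{minrk}_D(G)\le4$ and $\lambda^{\mathbb F}(G)\ge(\frac12-o(1))n^{1/4}$ for every field $\mathbb F$ of characteristic zero.*

In particular, $b^*$ underestimates the vector-linear rate by a factor $\Omega(N^{1/8})$, over all fields at once. Theorem 6.2 identifies a missing constraint: an explicit linear rank inequality that holds over every field and fails over $D$. A single member of the family gives the following.

**Theorem 1.4.** *(a) There are a finite system of non-commutative polynomial equations with integer coefficients and an $\varepsilon>0$ with the following property. The system has a solution in $D$, but whenever $t\times t$ matrices over a field are substituted for the unknowns, some equation has an error of rank greater than $\varepsilon t$. Hence $D$ is not linear sofic over any field or sequence of fields.*

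*(b) The ring $D\otimes_{\mathbb C}D$ is not stably finite. Moreover, there are division algebras $D_+,D_-$ over a field $K$ and elements $a,b\in D_+\otimes_K D_-$ with $ab=1\ne ba$.*

Finiteness of tensor products was studied by Montgomery [26]. To our knowledge, no division rings with either property in Theorem 1.4 were known.

Two limitations should be stated plainly. The alphabet $D$ is infinite, so Theorem 1.1 gives no upper bound on $\beta$, and we determine neither $\beta$ nor $\lambda^{\mathbb F}$ for random graphs. Also, although the lower bound in Theorem 1.3(a) covers every characteristic, we construct division rings only in characteristic zero.

Several ingredients are due to others. We rely on Cohn's theory of free fields [10, 11] and on Gurvits's operator scaling theorem [22]. Lemma 4.3 is essentially the rank bound for design matrices [6], in the block form of [16], and Lemma 4.2 follows the pattern of Forster's spectral argument [17]. Playing a graph against its complement goes back to Alon [2] and, in index coding, to Lubetzky and Stav [25]. The idea of taking the lexicographic product of two problems that no single field serves well is from [8]. What we add is the Completion Theorem and its use to turn these rank *lower* bounds into codes.

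Section 2 defines codes over rings and proves two product bounds. Section 3 proves the Completion Theorem, and Section 4 deduces Theorem 1.1. Section 5 treats linear programs and proves Theorem 1.2. Section 6 proves Theorems 1.3 and 1.4.

## 2 Definitions

Rings and homomorphisms are unital. Let $G$ be a directed graph without loops on $[n]$, and let $N(i)$ be the set of out-neighbors of $i$. An undirected graph is regarded as a symmetric directed graph. The complement $\overline G$ has out-neighborhoods $\overline N(i)=[n]\setminus(N(i)\cup\{i\})$. Put
$$\Omega_G=\{(i,j): j\notin N(i)\}.$$
This set contains the diagonal, and it records which messages each receiver lacks.

**Definition 2.1.** A *$(t,r)$-code* for $G$ over a ring $R$ consists of matrices $A_i\in R^{t\times r}$ and $B_i\in R^{r\times t}$, for $i\in[n]$, such that
$$A_iB_j=\delta_{ij}I_t\qquad\text{for all }(i,j)\in\Omega_G. \tag{2.1}$$
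The least $r$ for which a $(1,r)$-code exists is $\operatorname{minrk}_R(G)$. For a field $\mathbb F$, the infimum of $r/t$ over all $(t,r)$-codes is $\lambda^{\mathbb F}(G)$.

Given messages $x_j\in R^t$, the server sends $\sum_jB_jx_j\in R^r$. Receiver $i$ multiplies by $A_i$ and subtracts the terms it knows, which leaves $x_i$. Over a finite field every linear index code has this form, so $\lambda^{\mathbb F}$ agrees with the parameter of [8]. It is also called the fractional Haemers bound [9].

We will use the following observation. If a block matrix over a field has rank $r$, and its blocks on $\Omega_G$ equal $\delta_{ij}I_t$, then factoring it through $\mathbb F^r$ gives a $(t,r)$-code.

**Definition 2.2.** The *lexicographic product* $G\bullet H$ has vertex set $V(G)\times V(H)$. It has an arc from $(u,v)$ to $(u',v')$ when $uu'$ is an arc of $G$, or when $u=u'$ and $vv'$ is an arc of $H$.

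Part (i) of the next theorem is the concatenation of codes used in [8]. Part (ii) appears, for undirected graphs, in [9].

**Theorem 2.3.** *For every ring $R$ and field $\mathbb F$:*

*(i) $\operatorname{minrk}_R(G\bullet H)\le\operatorname{minrk}_R(G)\operatorname{minrk}_R(H)$;*

*(ii) $\lambda^{\mathbb F}(G\bullet H)\ge\lambda^{\mathbb F}(G)\,\lambda^{\mathbb F}(H)$.*

*Proof.* (i) Take a $(1,r)$-code $(A_u,B_u)$ for $G$ and a $(1,r')$-code $(A'_v,B'_v)$ for $H$. Define
$$\tilde A_{(u,v)}=A'_v(I_{r'}\otimes A_u),\qquad \tilde B_{(u,v)}=(I_{r'}\otimes B_u)B'_v .$$
Then $\tilde A_{(u,v)}\tilde B_{(u',v')}=A'_v\,(A_uB_{u'})\,B'_{v'}$. Consider a pair in $\Omega_{G\bullet H}$. If $u\ne u'$, then $(u,u')\in\Omega_G$ and the product is $0$. If $u=u'$, then $(v,v')\in\Omega_H$ and the product is $\delta_{vv'}$.

(ii) Take a $(t,r)$-code for $G\bullet H$. For each $u$, stack the matrices $A_{(u,v)}$ to form $\hat A_u$, and place the $B_{(u,v)}$ side by side to form $\hat B_u$. Factoring $\hat A_u\hat B_u$ gives a code for $H$, so
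$$s:=\min_u\operatorname{rank}\hat A_u\hat B_u\ge t\,\lambda^{\mathbb F}(H).$$
Choose $L_u,R_u$ with $L_u\hat A_u\hat B_uR_u=I_s$. The matrices $L_u\hat A_u$ and $\hat B_uR_u$ form an $(s,r)$-code for $G$. Hence $r\ge s\,\lambda^{\mathbb F}(G)$. ∎

The next lemma is where commutativity enters our lower bounds.

**Lemma 2.4.** *Let $(A_i,B_i)$ be a $(t,r)$-code for $G$, and let $(A_i',B_i')$ be a $(t',r')$-code for $\overline G$, over the same ring $R$. Suppose every entry of the first code commutes with every entry of the second. Then $I_{ntt'}=PQ$ for some matrices $P,Q$ over $R$, where $P$ has $rr'$ columns.*

*If $R$ is a division ring, it follows that $rr'\ge ntt'$. In particular, $\lambda^{\mathbb F}(G)\,\lambda^{\mathbb F}(\overline G)\ge n$ for every field $\mathbb F$.*

*Proof.* The commutation hypothesis gives
$$(A_i\otimes A'_i)(B_j\otimes B'_j)=A_iB_j\otimes A'_iB'_j.$$
For $i=j$ this is $I_{tt'}$. A pair with $i\ne j$ lies in $\Omega_G$ or in $\Omega_{\overline G}$, so the product is $0$. Let $P$ have block rows $A_i\otimes A_i'$ and let $Q$ have block columns $B_j\otimes B_j'$. The remaining statements follow by comparing ranks. ∎

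## 3 Low-rank completion over division rings

A scalar code for $G$ is a low-rank matrix with prescribed entries on $\Omega_G$. In this section we give a condition on a set $\Omega\subseteq[n]\times[n]$ under which all prescribed values have a low-rank completion.

Let $(Z_k)$ be a finite family of complex $d_1\times d_2$ matrices. A pair of subspaces $P\subseteq\mathbb C^{d_1}$, $Q\subseteq\mathbb C^{d_2}$ *annihilates* the family if $\xi^{\mathsf T}Z_k\eta=0$ for all $k$, all $\xi\in P$ and all $\eta\in Q$. The *non-commutative rank* of the family, written $\operatorname{nc}$, is the least value of $\operatorname{codim}P+\operatorname{codim}Q$ over annihilating pairs.

**Definition 3.1.** A *block matrix on $\Omega$* is an $n\times n$ array $Z=(Z_{ij})$ of complex matrices of a common size, with $Z_{ij}=0$ for $(i,j)\notin\Omega$. We write $\operatorname{rank}Z$ for the rank of the whole array and $\operatorname{nc}(Z)$ for the non-commutative rank of the family of its blocks. For a positive integer $r$, we call $\Omega$ *$r$-thin* if
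$$\operatorname{nc}(Z)\le r\cdot\operatorname{rank}Z$$
for every block matrix $Z$ on $\Omega$.

For a finite set $X$ of variables, the free algebra $\mathbb C\langle X\rangle$ has a universal division ring of fractions $\mathcal D(X)$, called the *free field*. A *linear matrix* is an expression $Z_0+\sum_{x\in X}Z_x\,x$ with complex matrix coefficients. We use three standard facts.

**(F1) Rank formula** [10, 18]. The rank of a linear matrix over $\mathcal D(X)$ equals the non-commutative rank of the family of all its coefficients, including $Z_0$.

**(F2) Extension** [10, 11]. Let $\varphi$ be a homomorphism from $\mathbb C\langle X\rangle$ to a division algebra over $\mathbb C$. Suppose that every square linear matrix that is invertible over $\mathcal D(X)$ has an invertible image under $\varphi$. Then $\varphi$ extends to an embedding of $\mathcal D(X)$.

**(F3) Amalgamation** [10, §5.3]. Given embeddings $\iota_1:E\to D_1$ and $\iota_2:E\to D_2$ of division algebras over $\mathbb C$, there are a division algebra $D'$ over $\mathbb C$ and embeddings $f_k:D_k\to D'$ with $f_1\iota_1=f_2\iota_2$.

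Fact (F2) is usually stated for all square matrices over $\mathbb C\langle X\rangle$. The version above is equivalent by Higman's linearization: after adjoining an identity block, elementary row and column operations make any such matrix linear.

**Theorem 3.2 (Completion Theorem).** *Let $\Omega$ be $r$-thin, and let $c_{ij}\in\mathbb C$ be given for $(i,j)\in\Omega$. There are a division algebra $D'$ over $\mathbb C$ and matrices $A\in D'^{\,n\times2r}$, $B\in D'^{\,2r\times n}$ such that $(AB)_{ij}=c_{ij}$ for all $(i,j)\in\Omega$.*

*Proof.* Let $E$ be the free field on variables $x_{ij}$, $(i,j)\in\Omega$. Let $D_0$ be the free field on variables $a_{ik},b_{kj}$, where $i,j\in[n]$ and $k\in[r]$. Put
$$K_{ij}=\sum_{k=1}^r a_{ik}b_{kj}.$$
We first show that the elements $K_{ij}$, $(i,j)\in\Omega$, behave as free variables, even though there may be far more than $2nr$ of them.

**Claim 3.3.** *If a $d\times d$ linear matrix $L=Z_0+\sum_{\Omega}Z_{ij}x_{ij}$ is invertible over $E$, then $L'=Z_0+\sum_\Omega Z_{ij}K_{ij}$ is invertible over $D_0$.*

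*Proof.* Suppose $L'$ is not invertible. Set $Z_{ij}=0$ outside $\Omega$, and let $\rho$ be the rank of the block matrix $(Z_{ij})$. Factor this matrix as $Z_{ij}=U_iW_j$, with $U_i\in\mathbb C^{d\times\rho}$ and $W_j\in\mathbb C^{\rho\times d}$. Then
$$L'=Z_0+\sum_{k=1}^r\mathbf U_k\mathbf W_k,\qquad\text{where}\quad \mathbf U_k=\sum_iU_ia_{ik},\quad \mathbf W_k=\sum_jW_jb_{kj}. \tag{3.1}$$
So $L'$ is a Schur complement in the linear matrix
$$\hat L=\begin{pmatrix}Z_0&\mathbf U_1&\cdots&\mathbf U_r\\ \mathbf W_1&-I_\rho&&\\ \vdots&&\ddots&\\ \mathbf W_r&&&-I_\rho\end{pmatrix},$$
and $\hat L$ is not invertible either. By (F1), its coefficients are annihilated by subspaces $\hat P,\hat Q\subseteq\mathbb C^d\oplus(\mathbb C^\rho)^r$ with
$$\dim\hat P+\dim\hat Q>d+r\rho. \tag{3.2}$$
Explicitly, all $(\xi_0,\dots,\xi_r)\in\hat P$ and $(\eta_0,\dots,\eta_r)\in\hat Q$ satisfy
$$\xi_0^{\mathsf T}U_i\eta_k=0\quad\text{and}\quad \xi_k^{\mathsf T}W_j\eta_0=0\qquad(i,j\in[n],\ k\in[r]), \tag{3.3}$$
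$$\xi_0^{\mathsf T}Z_0\eta_0-\sum_{k=1}^r\xi_k^{\mathsf T}\eta_k=0. \tag{3.4}$$

Let $P,Q\subseteq\mathbb C^d$ be the projections of $\hat P,\hat Q$ to the first summand. Define subspaces of $\mathbb C^\rho$ by
$$S=\sum_iU_i^{\mathsf T}P,\qquad T=\sum_jW_jQ.$$
Orthogonal complements below refer to the bilinear dot product. By (3.3),
$$\hat P\subseteq P\oplus(T^\perp)^r,\qquad \hat Q\subseteq Q\oplus(S^\perp)^r. \tag{3.5}$$

Restrict each $Z_{ij}$, viewed as a bilinear form, to $P\times Q$. This gives a block matrix $Z'$ on $\Omega$. Its rank $\rho'$ is the rank of the dot product on $S\times T$, so
$$\rho'=\dim T-\dim(T\cap S^\perp).$$
The dot product on $T^\perp\times S^\perp$ therefore has rank
$$\dim S^\perp-\dim(S^\perp\cap T)=\dim S^\perp-\dim T+\rho'.$$
Let $\rho_0$ be the rank of $Z_0$ on $P\times Q$. On the two ambient spaces in (3.5), the bilinear form in (3.4) has rank
$$\rho_0+r(\dim S^\perp-\dim T+\rho').$$
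If a bilinear form vanishes on a pair of subspaces, their codimensions add up to at least its rank. Hence
$$\begin{aligned}\dim\hat P+\dim\hat Q&\le\dim P+\dim Q+r(\dim T^\perp+\dim S^\perp)-\rho_0-r(\dim S^\perp-\dim T+\rho')\\&=\dim P+\dim Q+r\rho-\rho_0-r\rho'.\end{aligned}$$
Together with (3.2), this gives
$$\dim P+\dim Q>d+\rho_0+r\rho'. \tag{3.6}$$

Since $\Omega$ is $r$-thin, $\operatorname{nc}(Z')\le r\rho'$. We can therefore shrink $P$ and $Q$, by at most $r\rho'$ dimensions in total, so that they annihilate every $Z_{ij}$. Shrinking $Q$ by at most $\rho_0$ further dimensions makes them annihilate $Z_0$ too. By (3.6), the two dimensions still add up to more than $d$. So $L$ is not invertible, by (F1). ∎

By Claim 3.3 and (F2), the map $x_{ij}\mapsto K_{ij}$ extends to an embedding $\iota_1:E\to D_0$. Replacing each $x_{ij}$ by $x_{ij}+c_{ij}$ does not change the span of the coefficients of a linear matrix, so by (F1) it preserves invertibility over $E$. Hence $x_{ij}\mapsto K_{ij}+c_{ij}$ also extends to an embedding $\iota_2:E\to D_0$.

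Apply (F3) to $\iota_1$ and $\iota_2$. We obtain embeddings $f_1,f_2:D_0\to D'$ with
$$f_1(K_{ij})=f_2(K_{ij})+c_{ij}\qquad\text{for all }(i,j)\in\Omega .$$
Write $\mathbf a=(a_{ik})$ and $\mathbf b=(b_{kj})$. The required matrices are
$$A=\begin{pmatrix}f_1(\mathbf a)&-f_2(\mathbf a)\end{pmatrix},\qquad B=\begin{pmatrix}f_1(\mathbf b)\\f_2(\mathbf b)\end{pmatrix}.\qquad ∎$$

*Remark.* Thinness exactly characterizes the generic completion problem. The embedding $\iota_1$ shows that if $\Omega$ is $r$-thin, then the partial matrix $(x_{ij})_{\Omega}$ has a completion of rank at most $r$ over a division algebra containing $E$. Conversely, given such a completion, the factorization (3.1) with $Z_0=0$ and fact (F1) give $\operatorname{nc}(Z)\le r\operatorname{rank}Z$.

## 4 Operator scaling and index coding

We now give two criteria for thinness. Both use the following theorem of Gurvits [22].

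**(F4) Operator scaling.** Let $(Z_k)$ be a finite family of complex $d\times d$ matrices with non-commutative rank $d$. For every $\varepsilon>0$ there are invertible matrices $L,R$ such that $Y_k=LZ_kR$ satisfy
$$\Big\|\sum_kY_kY_k^*-I\Big\|\le\varepsilon\qquad\text{and}\qquad\Big\|\sum_kY_k^*Y_k-I\Big\|\le\varepsilon.$$

**Lemma 4.1 (Balancing).** *Let $Z$ be a block matrix on $\Omega$ with $\operatorname{nc}(Z)=d\ge1$. There is a block matrix $Y$ on $\Omega$, with $d\times d$ blocks, such that $\operatorname{rank}Y\le\operatorname{rank}Z$ and*
$$\sum_{i,j}Y_{ij}Y_{ij}^*=\sum_{i,j}Y_{ij}^*Y_{ij}=I_d.$$

*Proof.* By (F1), the linear matrix $\sum Z_{ij}x_{ij}$ has an invertible $d\times d$ submatrix. Keep only the corresponding rows and columns in each block. The new blocks have non-commutative rank $d$, so (F4) applies to them.

Let $\varepsilon\to0$. The scaled block matrices are bounded, vanish outside $\Omega$, and have rank at most $\operatorname{rank}Z$. Any limit point $Y$ has the required properties. ∎

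For such a $Y$, put $R_i=\sum_jY_{ij}Y_{ij}^*$ and $C_j=\sum_iY_{ij}^*Y_{ij}$. Writing $\|\cdot\|_F$ for the Frobenius norm, we have
$$0\preceq R_i\preceq I,\qquad 0\preceq C_j\preceq I,\qquad \sum_i\operatorname{tr}R_i=\sum_j\operatorname{tr}C_j=\|Y\|_F^2=d. \tag{4.1}$$
To prove that $\Omega$ is $r$-thin, it suffices to show that $d\le r\operatorname{rank}Y$ for every such $Y$.

**Lemma 4.2 (Spectral Inequality).** *Let $\Omega$ be non-empty. If $E\in\mathbb C^{n\times n}$ equals $1$ on $\Omega$, then $\Omega$ is $\lceil\|E\|\rceil$-thin.*

*Proof.* Let $\rho=\operatorname{rank}Y$. Take a singular value decomposition $Y=u\sigma v^*$, where $\sigma$ is a positive diagonal $\rho\times\rho$ matrix and $u,v$ have orthonormal columns. Split $u$ and $v$ into $d\times\rho$ blocks $u_i$ and $v_j$, so that $Y_{ij}=u_i\sigma v_j^*$. Put
$$S_i=\sigma^{1/2}u_i^*u_i\sigma^{1/2},\qquad T_j=\sigma^{1/2}v_j^*v_j\sigma^{1/2}.$$
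Then $\|Y_{ij}\|_F^2=\operatorname{tr}(S_iT_j)$. Since $E_{ij}=1$ whenever $Y_{ij}\ne0$, the Cauchy–Schwarz inequality gives
$$d=\sum_{i,j}E_{ij}\operatorname{tr}(S_iT_j)\le\|E\|\Big(\sum_i\|S_i\|_F^2\Big)^{1/2}\Big(\sum_j\|T_j\|_F^2\Big)^{1/2}.$$
We have $u_i\sigma^2u_i^*=R_i\preceq I$, so $\|u_i\sigma\|\le1$. Therefore
$$\|S_i\|_F=\|u_i\sigma u_i^*\|_F\le\|u_i\sigma\|\,\|u_i\|_F\le\|u_i\|_F .$$
Summing gives $\sum_i\|S_i\|_F^2\le\|u\|_F^2=\rho$. In the same way $\sum_j\|T_j\|_F^2\le\rho$. Hence $d\le\|E\|\rho$. ∎

**Lemma 4.3 (Design Inequality).** *Suppose that for all $i\ne i'$ there are at most $s$ indices $j$ with $(i,j),(i',j)\in\Omega$. Then $\Omega$ is $(s+1)$-thin.*

*Proof.* We bound $\|YY^*\|_F^2$. By (4.1), the diagonal blocks contribute $\sum_i\operatorname{tr}R_i^2\le d$.

Each off-diagonal block $\sum_jY_{ij}Y_{i'j}^*$ has at most $s$ non-zero terms. So the off-diagonal blocks contribute at most
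$$s\sum_j\sum_{i,i'}\|Y_{ij}Y_{i'j}^*\|_F^2=s\sum_j\operatorname{tr}C_j^2\le sd .$$
Applying Cauchy–Schwarz to the eigenvalues of $YY^*$ gives
$$d^2=(\operatorname{tr}YY^*)^2\le\operatorname{rank}Y\cdot\|YY^*\|_F^2\le\operatorname{rank}Y\cdot(s+1)d.\qquad ∎$$

***Proof of Theorem 1.1.*** For a directed graph $G$, let $r(G)$ be the least $r$ for which $\Omega_G$ is $r$-thin. Lemma 4.2 gives $r(G)\le\lceil\|E\|\rceil$ in case (a), and Lemma 4.3 gives $r(G)\le s+1$ in case (b).

Apply Theorem 3.2 with $c_{ij}=\delta_{ij}$. The rows of $A$ and the columns of $B$ form a $(1,2r(G))$-code for $G$ over a division algebra $D_G$.

There are countably many finite directed graphs. Amalgamate the algebras $D_G$ over $\mathbb C$ one at a time using (F3), and let $D$ be the union of the resulting chain. ∎

## 5 Linear programming bounds

A finite family of subspaces $(X_k)$ of a finite-dimensional vector space has a dimension function $h(S)=\dim\sum_{k\in S}X_k$. Call a linear inequality on set functions *skew-valid* if it holds for all dimension functions over all division rings of characteristic zero.

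**Definition 5.1.** Let $G$ have vertex set $V$, and let $e$ be a new symbol standing for the broadcast. The bound $b^*(G)$ is the infimum of $h(\{e\})$ over set functions $h$ on $V\cup\{e\}$ that satisfy every skew-valid inequality together with the constraints
$$h(S)=|S|\quad(S\subseteq V),\qquad h(V\cup\{e\})=|V|,\qquad h(N(i)\cup\{i,e\})=h(N(i)\cup\{e\})\quad(i\in V).$$

Monotonicity and submodularity are skew-valid. Setting $z_S=h(S\cup\{e\})$ thus shows that $b^*$ is at least the bound $b$ of [8].

The two standard ways of adjoining auxiliary variables are also available over any division ring. A common information of two subspaces is their intersection. For a copy over a subspace $X_0$ of the ambient space $X$, take
$$(X\oplus X)\big/\{(x,-x):x\in X_0\}.$$
This space contains two copies of the whole arrangement, which share $X_0$ and are independent modulo $X_0$.

Hence every inequality derived from the Shannon inequalities by any number of these steps is skew-valid. This includes the inequalities of Ingleton and of Zhang and Yeung, and those derived in [14, 15].

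***Proof of Theorem 1.2.*** Take a $(1,r)$-code for $G$ over $D$. Let $A$ be the matrix with rows $A_i$ and $B$ the matrix with columns $B_j$.

In the left vector space $D^n$ of row vectors, let $X_i$ be the $i$-th coordinate line and let $X_e$ be the span of the rows of $B$. Row $i$ of $AB$ lies in $X_e$. By (2.1), it equals the $i$-th unit vector plus a combination of the unit vectors indexed by $N(i)$. Therefore
$$X_i\subseteq X_e+\sum_{j\in N(i)}X_j.$$
So the dimension function of this arrangement is feasible in Definition 5.1, and $b^*(G)\le\dim X_e\le r$.

Now let $M$ be the adjacency matrix of $G_{n,1/2}$, and let $J$ be the all-ones matrix. The matrix $E=J-2M$ equals $1$ on $\Omega_{G_{n,1/2}}$. It is symmetric, and its entries above the diagonal are independent uniform signs. By the theorem of Füredi and Komlós [19], $\|E\|=(2+o(1))\sqrt n$ with probability tending to $1$. Theorem 1.1(a) completes the proof. ∎

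## 6 Separation between commutative and non-commutative rates

We seek a graph that is dense enough for part (a) of Theorem 1.1 to give a short code, and sparse enough for part (b) to apply to its complement. Projective planes meet both requirements.

### 6.1 Codes from projective planes

Let $q$ be a prime power and $n=q^2+q+1$. By Singer's theorem [27], there is a set $S\subseteq\mathbb Z_n$ of size $q+1$ such that every non-zero residue is a difference of two elements of $S$ in exactly one way. After a translation we may assume that $0\in S$.

Let $H_q$ be the directed graph on $\mathbb Z_n$ with $N(i)=i+(S\setminus\{0\})$. Define
$$G_q=H_q\bullet\overline{H_q},\qquad r_q=2\big\lceil(q+1)(\sqrt q+1)\big\rceil .$$

**Proposition 6.1.** *We have $\operatorname{minrk}_D(\overline{H_q})\le4$ and $\operatorname{minrk}_D(H_q)\le r_q$.*

*Proof.* In $\overline{H_q}$, the messages unknown to receiver $i$ form the set $i+S$. Two distinct translates of $S$ share exactly one element. So Theorem 1.1(b) applies with $s=1$.

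Let $C$ be the $0/1$ matrix with $C_{ij}=1$ exactly when $j-i\in S$. Then $CC^{\mathsf T}=qI+J$ and $CJ=JC=(q+1)J$. Put $C_0=C-\frac{q+1}{n}J$. Since $(q+1)^2=n+q$,
$$C_0C_0^{\mathsf T}=q\big(I-\tfrac1nJ\big),$$
so $\|C_0\|=\sqrt q$. The adjacency matrix of $H_q$ is $C-I$. Hence the matrix
$$E=J-\frac n{q+1}(C-I)=\frac n{q+1}(I-C_0)$$
equals $1$ on $\Omega_{H_q}$ and has norm at most $(q+1)(\sqrt q+1)$. Apply Theorem 1.1(a). ∎

***Proof of Theorem 1.3.*** The graph $G_q$ has $N=n^2=(1+o(1))q^4$ vertices. By Theorem 2.3(i) and Proposition 6.1,
$$\operatorname{minrk}_D(G_q)\le4r_q=(8+o(1))N^{3/8}.$$
By Theorem 2.3(ii) and Lemma 2.4, every field $\mathbb F$ satisfies
$$\lambda^{\mathbb F}(G_q)\ge\lambda^{\mathbb F}(H_q)\,\lambda^{\mathbb F}(\overline{H_q})\ge n=N^{1/2}.$$
This proves (a).

For (b), take the graphs $\overline{H_q}$. Consider a $(t,r)$-code for $\overline{H_q}$ over a field of characteristic zero. Its entries generate a subfield that embeds in $\mathbb C$, which is central in $D$. Apply Lemma 2.4 over $D$ to this code and the $(1,r_q)$-code for $H_q$. We obtain
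$$r/t\ge n/r_q=\big(\tfrac12-o(1)\big)n^{1/4}.\qquad ∎$$

### 6.2 An inequality that requires commutativity

For a dimension function $h$, write $h(v\mid T)=h(T\cup\{v\})-h(T)$.

**Theorem 6.2 (Commutative Inequality).** *Let $V$ be the vertex set of $G_q$. Every family of subspaces $(X_v)_{v\in V}$ of a finite-dimensional vector space over a field satisfies*
$$\sum_{v\in V}h\big(v\mid\overline N(v)\big)\le n\,h(V). \tag{6.1}$$
*Over $D$ there is a family for which the left side exceeds the right side by a factor of at least $n/(4r_q)=\Omega(n^{1/4})$.*

*Proof.* The translations of $V=\mathbb Z_n\times\mathbb Z_n$ are automorphisms of $G_q$. Define
$$\tilde X_v=\bigoplus_{g\in V}X_{v+g},$$
with the summand indexed by $g$ lying in its own copy of the ambient space. These subspaces span a space $\tilde X$ of dimension $n^2h(V)$.

Let $t$ be the left side of (6.1); we may assume $t>0$. Modulo $\sum_{u\in\overline N(v)}\tilde X_u$, the space $\tilde X_v$ has dimension exactly $t$. So there are linear maps $B_v:\mathbb F^t\to\tilde X_v$ and $A_v:\tilde X\to\mathbb F^t$ such that $A_vB_v=I_t$ and $A_v$ vanishes on $\tilde X_u$ for all $u\in\overline N(v)$. These maps form a $(t,n^2h(V))$-code for $G_q$. Since $\lambda^{\mathbb F}(G_q)\ge n$, inequality (6.1) follows.

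Over $D$, take a $(1,4r_q)$-code for $G_q$, and let $X_v=B_vD$ in the right vector space $D^{4r_q}$. The functional $A_v$ shows that $h(v\mid\overline N(v))=1$. So the left side of (6.1) is $n^2$, while the right side is at most $4r_qn$. ∎

### 6.3 Consequences for division rings

***Proof of Theorem 1.4.*** Fix $q=121$, so that $n=14763$ and $r_q=2928$.

(a) Take as unknowns the entries of a $(1,2928)$-code for $H_q$ and of a $(1,4)$-code for $\overline{H_q}$. Take as equations the conditions (2.1) for both codes. By Proposition 6.1, this system has a solution in $D$.

Let $\varepsilon=n^{-2}$. Suppose that $t\times t$ matrices over a field $\mathbb F$ satisfy every equation up to an error of rank at most $\varepsilon t$. The two block matrices $(A_iB_j)$ have ranks at most $2928t$ and $4t$. Each has at most $n^2$ incorrect blocks, and correcting all of them raises its rank by at most $n^2\varepsilon t=t$. Therefore
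$$\lambda^{\mathbb F}(H_q)\,\lambda^{\mathbb F}(\overline{H_q})\le2929\cdot5=14645<n,$$
contradicting Lemma 2.4.

A homomorphism from $D$ to a rank-metric ultraproduct of matrix rings over fields would supply such matrices. So no such homomorphism exists, and $D$ is not linear sofic.

(b) Let $R=D\otimes_{\mathbb C}D$. Place the code for $H_q$ in $D\otimes1$ and the code for $\overline{H_q}$ in $1\otimes D$. By Lemma 2.4, $I_n=PQ$ over $R$ with inner dimension $4\cdot2928<n$. Pad $P$ and $Q$ with zeros to obtain $a,b\in M_n(R)$. Then $ab=I_n$, but the last row of $b$ is zero, so $ba\ne I_n$. Thus $R$ is not stably finite.

It remains to absorb the matrices into the tensor product. Let $\zeta$ be a primitive $n$-th root of unity. Adjoin to $D$ variables $x,y$ that commute with $D$ and satisfy $yx=\zeta^{\pm1}xy$. The resulting skew polynomial rings are Noetherian domains. Let $D_\pm$ be their division rings of fractions. The field $K=\mathbb C(x^n,y^n)$ is central in both.

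In $T=D_+\otimes_KD_-$, the invertible elements $u=x\otimes x^{-1}$ and $v=y\otimes1$ satisfy $u^n=1$ and $vu=\zeta uv$. Put $p=\frac1n\sum_{k=0}^{n-1}u^k$. The idempotents $v^kpv^{-k}$, for $1\le k\le n$, are the spectral idempotents of $u$. They are therefore orthogonal and sum to $1$.

It follows that the elements $e_{kl}=v^kpv^{-l}$ form a system of non-zero $n\times n$ matrix units. They commute with the image of $R$ in $T$, so they define a homomorphism $M_n(R)\to T$. The images of $a$ and $b$ satisfy $ab=1$ and $e_{nn}b=0$. Hence $ba\ne1$. ∎
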